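\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=27mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=2.2em}
\newcommand{\R}{\mathbb R}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\bH}{\mathbb H}\newcommand{\bL}{\mathbb L}
\newcommand{\bE}{\mathbb E}\newcommand{\bX}{\mathbb X}
\newcommand{\bY}{\mathbb Y}
\newcommand{\cA}{\mathcal A}\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}\newcommand{\cW}{\mathcal W}
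\newcommand{\eps}{\varepsilon}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\sw}{\operatorname{sw}}

\title{Finite-Time Blow-Up and Global Strong Solutions for Maxwell--Stefan Diffusion with Constant Friction Coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bothe recently proved that the normalized Maxwell--Stefan system has global strong solutions for large data if the friction coefficients are additive or multiplicative, or if there are three species. We show that this fails for general coefficients. For some number of species and some constant positive frictions, every bounded $C^{2+\alpha}$ domain in $\R^3$ carries uniformly positive classical solutions that become discontinuous in finite time. The singularity is asymptotically discretely self-similar. We also extend the positive results. Global strong solvability and exponential convergence hold for all compatible nonnegative data on an open set of frictions containing all positive divided differences $f_{ij}=(v_i-v_j)/(u_i-u_j)$ and the three classes above. This part rests on a Liouville theorem for ancient weak solutions.
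\end{abstract}

\section{Introduction and main results}

\subsection{Maxwell--Stefan diffusion and the regularity problem}

For $N$ species and constant frictions $f_{ij}=f_{ji}>0$, the normalized Maxwell--Stefan system is
\begin{equation}\label{MS}
\partial_ty_i+\Div J_i=0,\qquad
\nabla y_i=\sum_{j\ne i}f_{ij}(y_iJ_j-y_jJ_i),\qquad
\sum_iy_i=1,\quad \sum_iJ_i=0 .
\end{equation}
Solving for the fluxes gives $\partial_ty=\Div(A(y)\nabla y)$. Here $A(y)$ acts on vectors with zero sum and is smooth near the closed simplex \cite{Bo11,HMPW}.

Let $\Omega\subset\R^d$ be a bounded domain of class $C^{2+\alpha}$, impose no-flux conditions, and let $p>d+2$. We call $y^0\in W_p^{2-2/p}(\Omega)$ \emph{compatible} if it takes values in the closed simplex and $\partial_\nu y^0=0$. Such a datum has a unique maximal strong solution, of class $W^{2,1}_p$ locally in time. This solution stays in the closed simplex and is classical for $t>0$ \cite[Theorems 3.2--3.4]{HMPW}.

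Bothe \cite{B1} proved that the solution is global when $d\ge2$, the datum is uniformly positive, and $f_{ij}=g_i+g_j$ with $0<g_1<\dots<g_N$. The natural question is whether any condition on $f$ is needed. We weaken the condition, and we show that it cannot be removed.

\subsection{Main results and proof structure}

\begin{definition}
A family $f_{ij}=f_{ji}>0$ is a \emph{slope family} if on every set $I$ of at least two species there are real functions $u$ and $v$, with $u$ nonconstant, such that $f_{ij}(u_i-u_j)=v_i-v_j$ for all $i\ne j$ in $I$.
\end{definition}

The basic example is $f_{ij}=(v_i-v_j)/(u_i-u_j)$ with $u$ and $v$ strictly increasing. Every positive family $g_i+g_j$ is a slope family, even if some $g_i$ coincide or one is negative. Indeed, take $u=g$ and $v=g^2$, unless $g$ is constant on $I$, in which case any $u$ works. The choice $u=1/b$, $v=-b$ covers $f_{ij}=b_ib_j$ in the same way. Every ternary family is additive with real $g_i$.

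\begin{theorem}[Global strong solvability near slope families]\label{thmA}
For every $N\ge2$ and $d\ge1$ there is an open set of friction families, containing all slope families, with the following property. On every bounded $C^{2+\alpha}$ domain in $\R^d$, every compatible datum has a global strong solution, which converges exponentially in $C^1(\overline\Omega)$ to its mean.
\end{theorem}

\begin{theorem}[Finite-time blow-up]\label{thmB}
There are $N$ and constants $f_{ij}=f_{ji}>0$ with the following property. For every bounded $C^{2+\alpha}$ domain $\Omega\subset\R^3$ and every $x_0\in\Omega$, there is a uniformly positive compatible datum $y^0\in C^2(\overline\Omega)$ whose maximal existence time $T$ is finite. The solution stays in a compact subset of the open simplex,
\[
\|\nabla y(t)\|_\infty\asymp(T-t)^{-1/2}\qquad(t\uparrow T),
\]
and $y(T,\cdot)$ is continuous away from $x_0$ but has no limit at $x_0$. The datum can be chosen arbitrarily close in $L^1(\Omega)$ to any positive constant composition.
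\end{theorem}

For Theorem~\ref{thmB} we construct a solution on $\R^3\times(-\infty,0)$ with $Y(2x,4t)=Y(x,t)$. It consists of a solvent and two kinds of dilute species.

The \emph{slow} species come in pairs. If a pair is driven by suitable divergence-free forces, it can sustain almost any self-similar density profile (Section~\ref{sec:pairs}). The \emph{fast} species have small amplitude. To leading order they solve a linear elliptic system whose resistances are the slow densities. For suitable resistances this system has a bounded nonconstant self-similar solution (Section~\ref{sec:static}).

It remains to close the loop. By adding fast species, we make the friction force on the slow species approximate the force they need (Section~\ref{sec:networks}). The symmetry $f_{ij}=f_{ji}$ is no obstacle, because two copies of a fast system with opposite signs exert opposite forces. We then restore the time derivative of the fast species and remove all errors by a fixed-point argument, in which the constants $f_{ij}$ are among the unknowns (Sections~\ref{sec:fast} and~\ref{sec:profile}). Section~\ref{sec:local} transfers the singularity to a bounded domain.

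\subsection{Relation to existing theory}

Global weak solutions for general frictions are due to J\"ungel and Stelzer \cite{JS}. Their partial regularity was proved by Braukhoff, Raithel and Zamponi \cite{BRZ}, following Giaquinta and Struwe \cite{GS}. After \cite{B1}, Bothe obtained global strong solutions for $N=3$ with nonnegative data \cite{B2}. He also treated an affine Darken class with positive data, whose constant-friction members are multiplicative \cite{B3}. Theorem~\ref{thmA} contains these global existence results for constant frictions. Its proof uses the interlacing roots of \cite{B1}, but no De Giorgi iteration. The shifted entropy, the reduction to ancient solutions by reflection, and the passage to nearby coefficients are used for a ternary Darcy model in \cite{B4}.

Singular solutions of elliptic systems go back to De Giorgi \cite{DG}. Star\'a and John \cite{SJ} and Mooney \cite{Mo} constructed parabolic systems that lose continuity in finite time. There the coefficient functions are adapted to the solution, whereas \eqref{MS} leaves only finitely many constants free. The idea of assembling a blow-up from components that perform simple operations is inspired by Tao \cite{Tao}. Realizing a resistor network by thin conducting tubes is a known device in homogenization; see \cite{CS}.

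\subsection{Framework and organization}

Section~2 proves Theorem~\ref{thmA}, and Sections 3--9 prove Theorem~\ref{thmB}. We write $Q_r(q)$ for the backward parabolic cylinder with vertex $q$. A matrix function $B$ is \emph{parabolic} if $HB$ is uniformly positive definite for some smooth symmetric $H>0$. We use the following standard results.

\smallskip\noindent
(L) Let $B$ be parabolic and uniformly continuous, and let $\partial_tu-\Div(B\nabla u)=\Div F$. Then $\|\nabla u\|_{L^q(Q_1)}\le C(\|\nabla u\|_{L^2(Q_2)}+\|F\|_{L^q(Q_2)})$ for $2\le q<\infty$ \cite{DK}. We also use the Schauder and elliptic versions of this estimate, and maximal $L^p$ regularity for the Neumann problem \cite{DHP}. In particular, H\"older continuous weak solutions of \eqref{MS} are smooth.

\smallskip\noindent
(M) Let $B$ be bounded and uniformly positive definite, measurable in $x$, and uniformly continuous in $t$ with values in $L^\infty$. Then $\partial_t-\Div B\nabla$ has maximal $L^q$ regularity in $H^{-1}$, with a constant controlled by these bounds and this modulus \cite{ACFP}.

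\smallskip\noindent
(G) Suppose the derivative of a $C^1$ map $\Psi$ between Banach spaces is onto at $x_0$. If $\|\Psi(x_0)\|$ is small in terms of the surjectivity constant and the modulus of continuity of $D\Psi$, then $\Psi$ has a zero within $C\|\Psi(x_0)\|$ of $x_0$, at which the derivative is again onto \cite{Gr}.

\section{Slope families and global strong existence}

\subsection{Entropy and regularity under small excess}

\begin{lemma}[Shifted entropy, cf.\ \cite{B4}]\label{entropy}
For $f$ in a compact set of positive families there are $\eps,c>0$ such that $\mathfrak h(y)=\sum_i(y_i+\eps)\log(y_i+\eps)$ satisfies $v\cdot\mathfrak h''(y)A(y)v\ge c|v|^2$ on the closed simplex, whenever $\sum_iv_i=0$.
\end{lemma}

\begin{proof}
Otherwise there are convergent sequences of $f$, $y$ and unit vectors $v$, with $\eps\to0$, along which $\sum_iv_iw_i/(y_i+\eps)$ has nonpositive upper limit, where $w=A(y)v$. We have $v_i=w_i\sum_{j\ne i}f_{ij}y_j+O(y_i)$. If $y_i\to0$, the $i$-th term is therefore at least $cv_i^2/(y_i+\eps)-Cy_i$. The other terms are bounded, so $v_i,w_i\to0$ for these $i$. The sum of the other terms then tends to $\frac12\sum f_{ij}y_iy_j(w_i/y_i-w_j/y_j)^2$, taken over the species with positive limit. This is positive, because $w\ne0$ and $\sum_iw_i=0$.
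\end{proof}

A \emph{weak solution} has values in the closed simplex and $\nabla y\in L^2_{\rm loc}$. It is \emph{ancient} if it is defined on $\R^d\times(-\infty,0)$. Let $\ex(q,r)$ be the mean square deviation of $y$ from its average on $Q_r(q)$. To treat the boundary we also allow the equation
\begin{equation}\label{metric}
\partial_ty=\sum_{a,b}\partial_a\bigl(\gamma^{ab}(x)A(y)\partial_by\bigr),\qquad \gamma=\gamma^{\sf T}\text{ measurable}.
\end{equation}

\begin{lemma}\label{epsreg}
There is $\eps_0>0$, locally uniform in $f$, such that the following holds if $\|\gamma-I\|_\infty\le\eps_0$. Weak solutions of \eqref{metric} on $Q_2$ are relatively compact in $L^2(Q_1)$, with gradients bounded in $L^2(Q_1)$. If $\ex(q,r)\le2\eps_0$, the parabolic $C^{1/2}$ seminorm of $y$ on $Q_{r/2}(q)$ is at most $Cr^{-1/2}$.
\end{lemma}

\begin{proof}
Test with $\chi^2(\mathfrak h'(y)-\mathfrak h'(\bar y))$, where $\bar y$ is the average of $y$ and $\chi$ is a cutoff. This gives $\int_{Q_1}|\nabla y|^2\le C\int_{Q_2}|y-\bar y|^2$, and compactness follows from the Aubin--Lions lemma. If $\ex(0,2)\to0$ and $\gamma\to I$, the same bounds show that $(y-\bar y)/\ex(0,2)^{1/2}$ subconverges in $L^2(Q_1)$ to a solution of a parabolic system with constant coefficients. Hence there is $\theta\in(0,1)$ such that $\ex(q,\theta r)\le\theta\ex(q,r)$ whenever $\ex(q,r)$ and $\gamma-I$ are small. Iteration and Campanato's criterion finish the proof.
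\end{proof}

\subsection{A Liouville theorem}

Call a linear form $m=c\cdot y$ a \emph{tracer} if there is $a\in(0,\infty)^N$ with $f_{ij}(c_i-c_j)=c_ia_j-c_ja_i$ for all $i\ne j$. Multiplying \eqref{MS} by $c_i$ and summing gives
\begin{equation}\label{tracer}
\nabla m=m\,(a\cdot J)-(a\cdot y)(c\cdot J),\qquad
\partial_tm=\Div\frac{\nabla m-m\,(a\cdot J)}{a\cdot y}.
\end{equation}
Each $y_i$ is a tracer, with $a_i=1$ and $a_j=f_{ij}$.

\begin{lemma}\label{touch}
Let $y$ be a nonconstant ancient weak solution with essential range $\mathcal R$, and let $m$ be a tracer with $\min_{\mathcal R}m=0$. Then there is a nonconstant ancient weak solution with range in $\mathcal R\cap\{m=0\}$.
\end{lemma}

\begin{proof}
Choose Lebesgue points $q_n$ with $m(y(q_n))\to0$. By Lemma~\ref{epsreg}, $\ex(0,r)>2\eps_0$ for all large $r$, since $y$ is nonconstant. Also $\ex(q_n,r)-\ex(0,r)\to0$ as $r\to\infty$. Hence $\ex(q_n,r_n)=\eps_0$ for some $r_n$. Rescale $Q_{r_n}(q_n)$ to $Q_1$ and pass to a limit. The limit is a nonconstant ancient weak solution with range in $\mathcal R$. It is smooth near the vertex, where $m=0$. By \eqref{tracer} and the strong maximum principle, $m=0$ on a small cylinder $Q_\rho$.

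Put $L=-\log(m+\eps)$ and test \eqref{tracer} with $\chi(x)^2/(m+\eps)$. This gives
\[
\frac d{dt}\int\chi^2L+c\int\chi^2|\nabla L|^2\le C\int\bigl(|\nabla\chi|^2+\chi^2|J|^2\bigr).
\]
Divide by $|\log\eps|$ and let $\eps\to0$. Since $L/|\log\eps|\to\mathbf 1_{\{m=0\}}$, this indicator has zero spatial gradient and is nonincreasing in time. It equals one on $Q_\rho$, and hence everywhere.
\end{proof}

\begin{proposition}\label{liouville}
For a slope family, every ancient weak solution is constant.
\end{proposition}

\begin{proof}
Take a counterexample with $N$ minimal, and then with the affine hull of $\mathcal R$ of minimal dimension. By Lemma~\ref{touch}, a tracer with minimum zero on $\mathcal R$ vanishes on $\mathcal R$. In particular every $y_i$ is bounded away from zero, since no species can be omitted.

Take $u,v$ for the set of all species. Let $u^1<\dots<u^M$ be the values of $u$, and let $Y_\alpha$ and $\mathcal J_\alpha$ be the sums of $y_i$ and $J_i$ over $I_\alpha=\{u=u^\alpha\}$. Then $v$ has a constant value $v^\alpha$ on $I_\alpha$, and $v^1<\dots<v^M$. For $k\in(u^\alpha,u^{\alpha+1})$ the form $m_k=\sum_iy_i/(u_i-k)$ is a tracer: take $a_i=(v_i-w)/(u_i-k)$ with any $w\in(v^\alpha,v^{\alpha+1})$.

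For fixed $y\in\mathcal R$, the value $m_k(y)$ increases from $-\infty$ to $+\infty$ as $k$ crosses this gap. Let $k_\alpha$ be the maximum over $\mathcal R$ of its zero. Then $\min_{\mathcal R}m_{k_\alpha}=0$, so $m_{k_\alpha}\equiv0$, and by \eqref{tracer} its flux vanishes too. The $M$ vectors $(1,\dots,1)$ and $(1/(u^\beta-k_\alpha))_\beta$ are linearly independent. Therefore all $Y_\alpha$ are constant and all $\mathcal J_\alpha$ vanish.

The friction between species in different sets $I_\alpha$ depends only on the two sets. So $(y_i/Y_\alpha)_{i\in I_\alpha}$ solves \eqref{MS} with frictions $Y_\alpha f_{ij}+\kappa_\alpha$, where $\kappa_\alpha>0$ is a constant. This is a slope family with fewer species. Hence $y$ is constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Fix a slope family. There is $\theta>0$ such that, for $f$ close to it and $\gamma$ close to $I$, every weak solution of \eqref{metric} on $Q_1$ has $\ex(0,\theta)\le\eps_0$. Otherwise rescaling and compactness would give an ancient solution with $\ex(0,1)\ge\eps_0$, contrary to Proposition~\ref{liouville}.

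Near a boundary point, a volume-preserving flattening and an even reflection turn the no-flux problem into \eqref{metric}, with $\gamma$ close to $I$ on small balls. By Lemma~\ref{epsreg}, a strong solution is therefore uniformly H\"older continuous on $[\tau,T_{\max})\times\overline\Omega$ for each $\tau>0$. As in \cite[Section 13]{B1}, we freeze the symmetrizer, here $\mathfrak h''$, and obtain a uniform $C^{1+\beta}$ bound from the conormal Schauder estimate. Then $\partial_ty-A(y)\Delta y$ is bounded. If $T_{\max}<\infty$, maximal regularity gives a compatible trace at $T_{\max}$, and the solution continues. So $T_{\max}=\infty$.

Lemma~\ref{entropy} and Poincar\'e's inequality give exponential decay of $\int_\Omega(\mathfrak h(y)-\mathfrak h(\bar y))\asymp\|y-\bar y\|_2^2$. Interpolation with the $C^{1+\beta}$ bound gives the decay in $C^1$.
\end{proof}

\section{Self-similar fields and analytical setup}

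From now on $d=3$ and $p=100$. Write $x=(x',x_3)$ and
\[
\bH=(\R^3\times(-\infty,0])\setminus\{0\},\qquad \varrho=(|x|^2-t)^{1/2},\qquad \xi=x/\sqrt{-t},\qquad I=(-4,-1).
\]
A function on $\bH$ has \emph{degree} $k$ if $u(2x,4t)=2^ku(x,t)$. It is \emph{static} if it does not depend on $t$. The quotient of $\bH$ by this scaling is compact, and norms are taken on $D=\{1\le\varrho\le4\}$. For $F$ of degree $-1$,
\begin{equation}\label{slab}
\|F\|_{L^q(D)}^q\asymp\int_I\int_{\R^3}|F|^q(1+|x|)^{q-5}\,dx\,dt .
\end{equation}

Let $\bL$ be the space of vector fields of degree $-1$ in $L^p(D)$, and let $\bE\subset\bL$ consist of the divergence-free fields. Let $\cA$ be the closure of the smooth functions of degree $0$ in the parabolic $C^{2/3}$ norm. A species is described by an element of
\[
\bX=\{(u,j):\ u\text{ has degree }0,\ \ \nabla u,\,j\in\bL,\ \ \partial_tu+\Div j=0\}.
\]
This space is reflexive. Its densities $u$ lie in $C^{1-5/p}$, so $(u,j)\mapsto u$ is compact from $\bX$ to $\cA$. Put $\mathbf e=(1,0)$ and $(u,j)\wedge(u',j')=uj'-u'j$.

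Let $G$ be the compact group generated by the parabolic dilations modulo the factor $2$, the rotations about the $x_3$-axis, and the reflection $x_2\mapsto-x_2$. It acts on all these spaces. Rational rotations, dilations by rational powers of $2$, and the reflection generate a dense subgroup $G_0$. Every finitely generated subgroup of $G_0$ is finite.

The identity component of $G$ is a two-torus. We label its Fourier modes by $(k,l)$, where $k$ is the angular frequency. A field is \emph{$G$-finite} if it has finitely many modes. By Whitney's theorem on even functions, a smooth function of degree $0$ and mode $(k,0)$, $k\in\{0,1\}$, has the form
\begin{equation}\label{reduced}
\eta=\Bigl(\frac{x_1+ix_2}{\varrho}\Bigr)^k\,\tilde\eta\Bigl(\frac{|x'|^2}{\varrho^2},\frac{x_3}{\varrho}\Bigr),
\end{equation}
where $\tilde\eta$ is smooth on $\Sigma=\{(a,b):a\ge0,\ a+b^2\le1\}$. The boundary of $\Sigma$ corresponds to the axis and to $t=0$.

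\begin{lemma}[Fredholm property]\label{fredholm}
Let $B$ be continuous, parabolic and of degree $0$. On functions of degree $0$, the operator $\partial_t-\Div B\nabla$ is Fredholm of index zero from
\[
\mathcal H_q=\{u\in L^p_tW^{1,q}_x:\ \partial_tu\in L^p_tW^{-1,q}_x\}
\]
to $L^p_tW^{-1,q}_x$, for $q\in\{2,p\}$. If $B$ is smooth, the same holds from $W^{2,1}_p$ to $L^p$.
\end{lemma}

\begin{proof}
Lower-order terms are compact, so after conjugation by $H^{1/2}$ we may assume that $B$ is positive definite. Add $\Lambda\varrho^{-2}$ with $\Lambda$ large, and test with $\varrho^{-3}u$ on the quotient. The boundary term at $t=0$ is nonnegative, and the remaining form is coercive. By Lions' theorem the shifted operator is invertible in the energy space. By local regularity it is invertible in each of the stated spaces.
\end{proof}

Let $\cD_1$ consist of the smooth $G$-finite fields in $\bE$ with compact support in $\xi$. Let $\cD$ consist of those that also vanish near the axis.

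\begin{lemma}[Cutting off divergence-free fields]\label{cutoff}
The space $\cD$ is dense in $\bE$. Moreover:
\begin{enumerate}
\item If $E\in\bE$ and all its spatial derivatives are bounded on $D$, then $E$ is a limit in $\bL$ of fields in $\cD_1$ that satisfy such bounds uniformly.
\item Every $E\in\cD_1$ is a limit in $\bL$ of fields $E^h\in\cD$ such that each $\partial_3^kE^h$, $k\ge0$, is uniformly bounded and $E^h=E$ outside $\{|\xi'|\le h,\ |\xi_3|\le C\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), $E=\curl\psi$ with $\psi=\int_0^1sE(sx,t)\times x\,ds$, and $\psi$ has bounded spatial derivatives. Multiply $\psi$ by a cutoff in $-t/(h\varrho^2)$ that vanishes near $t=0$, and take Fej\'er means on the torus.

For (ii), take a smooth $G$-finite potential $\psi$ with compact support in $\xi$, and put
\[
\varphi=\int_0^{x_3}\psi_3(0,s,t)\,ds+x'\cdot(\psi_1,\psi_2)(0,x_3,t).
\]
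Then $\psi-\nabla\varphi$ vanishes on the axis and for large $|\xi_3|$. Set $E^h=E-\curl(\chi(|\xi'|/h)(\psi-\nabla\varphi))$, where $\chi=1$ near $0$ and $\chi=0$ on $[1,\infty)$.

Finally, $\cD_1$ is dense in $\bE$. Use \eqref{slab}, cut off at a large radius, restore the divergence with the Bogovski\u\i\ operator on the cutoff annulus, mollify, and take Fej\'er means.
\end{proof}

For fields of degree $-1$ put $\|W\|_{q,r}=r^{-1/2}\|W\|_{L^q(-1,0;L^2(B_r))}$. H\"older's inequality, homogeneity and \eqref{slab} give
\begin{equation}\label{loss}
\|F\|_{p,r}\le Cr^{2/p}\|F\|_{\bL}\qquad(r\ge1).
\end{equation}

\begin{lemma}[An estimate uniform in the time scale]\label{shell}
Let $0\le\delta\le1$ and $2\le q<\infty$. Let $M$ be a matrix with entries in $\cA$ that is positive definite in a constant scalar product. If $W$ and $F$ have degree $-1$ and
\[
\delta^2\partial_tP+\Div W=0,\qquad \nabla P+MW=F,
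\]
then $\|W\|_{L^q(D)}\le C\|F\|_{L^q(D)}+C\sup_{1\le r\le1/\delta}\|W\|_{q,r}$, with $C$ independent of $\delta$.
\end{lemma}

\begin{proof}
For dyadic $r\le1/\delta$, cover $S_r=\{1+|x|\asymp r\}\times I$ by cylinders of radius $cr$ and duration $(c\delta r)^2$. If $\delta=0$, work on each time slice. After rescaling, $M$ has a uniform modulus of continuity on these cylinders. Summing (L) over them gives
\[
r^{1-3/q}\|W\|_{L^q(S_r)}\le C\|W\|_{q,r}+Cr^{1-3/q}\|F\|_{L^q(S_r')},
\]
where $S_r'$ is a slightly larger shell. By homogeneity, the part $|x|>1/\delta$ of \eqref{slab} corresponds to $\{|x|\asymp1/\delta\}\times(-1,0)$, where the same estimate holds. Multiply by $r^{-2/q}$ and sum the $q$-th powers.
\end{proof}

\section{Driven pairs}\label{sec:pairs}

A \emph{driven pair} consists of $\lambda>0$, two species $X_i=(z_i,j_i)\in\bX$ with $z_i>0$, and forces $E_i\in\bE$, such that
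\begin{equation}\label{pair}
\cP_i(X,E):=\nabla z_i-\lambda X_i\wedge(\mathbf e+X_{i'})-z_iE_i=0,\qquad\{i,i'\}=\{1,2\}.
\end{equation}
Its \emph{output} $\eta=z_1+z_2$ satisfies
\begin{equation}\label{output}
\lambda\partial_t\eta-\Delta\eta=-E_1\cdot\nabla z_1-E_2\cdot\nabla z_2 .
\end{equation}
In the variables $(\eta,z_1)$ the principal matrix is triangular with positive diagonal, hence parabolic. By Lemma~\ref{fredholm}, $D_X\cP:\bX^2\to\bL^2$ is Fredholm.

The pair is \emph{regular} if $D\cP:\bX^2\times\bE^2\to\bL^2$ is onto. It is \emph{admissible} if it is regular and $E_i\in\cD$. Admissible pairs are smooth on $\bH$. Rescaling time changes $\lambda$ and preserves admissibility.

\subsection{Prescribing the output}

In this subsection the axis of the coordinates is arbitrary. Put $\sigma=(|x'|^2-t)/x_3^2$. The set $\{\sigma=0\}$ consists of two rays. Call a smooth function $s$ of degree $0$ \emph{monotone} if $\partial_3s\ne0$ off the rays and, near each ray, $s$ is a function of $\sigma$ with nonzero derivative. An example is $x_3/\varrho$.

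\begin{lemma}\label{twodiv}
Let $s$ be monotone. Let $f,g$ be smooth of degree $-2$ and vanish near the rays. Then there is a field $V$ of degree $-1$, bounded on $D$ with all its spatial derivatives, such that $\Div V=f$ and $V\cdot\nabla s=g$.
\end{lemma}

\begin{proof}
After subtracting $ge_3/\partial_3s$ we may assume $g=0$. For $(x',t)\ne0$, the map $x_3\mapsto s$ is a diffeomorphism onto a fixed interval. Write $f/\partial_3s=\hat f(x',s,t)$. This function has compact support in $s$ and degree $-1$ in $(x',t)$. Put
\[
U=x'\int_0^1\hat f(\theta x',s,t)\,\theta\,d\theta,\qquad
V=\sum_{a=1}^2U_a\,(\partial_3s\,e_a-\partial_as\,e_3).
\]
The fields in parentheses are divergence free and tangent to the level sets of $s$. Hence $\Div V=\partial_3s\,\Div_{x'}U=f$. The derivative bounds follow from $|\nabla_{x'}^k\partial_s^l\hat f|\le C(|x'|^2-t)^{-(1+k)/2}$.
\end{proof}

\begin{lemma}\label{design}
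Let $\zeta>0$ be smooth, of degree $0$, and constant near the rays. There are regular pairs with $\lambda=1$, whose forces are bounded with all spatial derivatives, such that positive multiples of their outputs converge to $\zeta$. The convergence holds in $\cA$, uniformly for the spatial gradients, and in $C^\infty$ away from the rays.
\end{lemma}

\begin{proof}
Put $r_i=(1+z_{i'})/z_i$. Equation \eqref{pair} says that $E_i=\nabla\log z_i+r_ij_i-j_{i'}$. For given densities we therefore need fluxes with
\begin{equation}\label{constraints}
\Div j_i=-\partial_tz_i,\qquad j_i\cdot\nabla r_i=-\Delta\log z_i-z_i\partial_tr_i .
\end{equation}
Given the first equations, the second is equivalent to $\Div E_i=0$. Write $z_i=s_i/(1-s_1-s_2)$, so that $r_i=1/s_i-1$. Start from
\[
s_1=\frac12+\frac{x_3}{4\varrho},\qquad s_2=1-s_1-\frac\eps\zeta .
\]
For small $\eps$ both functions are monotone, and $\eps\eta=\zeta-\eps$.

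We make three further changes, each arbitrarily small in the stated sense. First, near the rays we change $s_i$ as a function of $\sigma$ so that $r_i$ becomes affine in $\sigma$. Second, we compose $s_2$ with a small rotation, so that its rays differ from those of $s_1$.

Third, consider a ray of $s_1$, near which $r_1=r^*+b\sigma$. There $z_1$ is a smooth function of $(x'/x_3,t/x_3^2)$. Choose a unit vector $\omega\in\R^2$ and a local solution $Z(\tau)$ of
\[
\bigl((1+\tau^2)(\log Z)'\bigr)'=bZ
\]
such that $Z(\omega\cdot x'/x_3)$ has the same value and spatial gradient as $z_1$ on the ray. Replace $z_1$ by $z_1+\chi(\sigma/h)(Z-z_1)$, keeping $s_1$ fixed. This changes $s_2=1-s_1-s_1/z_1$ by $O(h)$ and its gradient by $O(\sqrt h)$, away from the rays of $s_2$. So $s_2$ remains monotone. Near the ray we now have $\partial_tz_1=0$ and $\Delta\log z_1=bz_1/x_3^2=-z_1\partial_tr_1$. Treat the other three rays in the same way.

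The right-hand sides in \eqref{constraints} now vanish near the rays of $r_i$, and Lemma~\ref{twodiv} provides $j_i$.

To prove regularity, let $F\in\bL$ be smooth and vanish near the rays. Take $V$ with $\Div V=0$ and $V\cdot\nabla r_1=\Div F$. The derivative $D\cP$ maps the variation $\dot j_1=V$, $\dot E_1=r_1V-F$, $\dot E_2=-V$ to $(z_1F,0)$. The same works for the second component. So the range of $D\cP$ is dense. It contains a closed subspace of finite codimension, so it is all of $\bL^2$.
\end{proof}

\subsection{Outputs of admissible pairs}

\begin{proposition}\label{rich}
\begin{enumerate}
\item Every positive smooth function of degree $0$ is a limit of positive combinations of outputs of admissible pairs, in $\cA$ and uniformly for the spatial gradients.
\item Let $k\in\{0,1\}$, and write the components of mode $(k,0)$ of these outputs as in \eqref{reduced}. At every point of $\Sigma$, the $1$-jets of the functions $\tilde\eta$ span $\mathbb C^3$.
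\end{enumerate}
\end{proposition}

\begin{proof}
At a regular pair, finitely many variations of $E$ in $\cD^2$ span a complement of the range of $D_X\cP$, since $\cD$ is dense in $\bE$. By (G), every nearby force belongs to a nearby regular pair after a small correction in these directions. Apply this to a pair from Lemma~\ref{design} twice, first with Lemma~\ref{cutoff}(i) and then with Lemma~\ref{cutoff}(ii). The resulting pairs are admissible.

In each step the densities converge in $\cA$, and the forces are bounded with all derivatives in certain directions. These are all spatial directions in the first step, and $x_3$ in the second. Difference quotients and (L) bound the corresponding derivatives of $\nabla z_i$ in every $L^q$. By \eqref{output}, the corresponding derivatives of $\eta$ are bounded in $W^{2,1}_p$. So they converge uniformly, together with their gradients. In the second step the convergence is also smooth off the axis and near $t=0$.

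Every positive smooth function is a sum of two positive ones, each constant near the rays of some axis. This proves (i).

For (ii), fix a point of $\Sigma$ and choose the rays off the corresponding $G$-orbit. Differences of functions $\zeta$ are arbitrary near this orbit, which settles interior points.

At a point with $t=0$, the spatial derivatives of all orders can be approximated. So the value of $\tilde\eta$ and its derivative along $t=0$ are unrestricted. By \eqref{output}, the difference of outputs $\eta(x,2t)-\eta(x,t)$ vanishes at $t=0$ and has time derivative $\Delta\eta$ there. This can be made nonzero, and it gives the remaining direction.

On the axis with $t<0$, write the component as $(x_1+ix_2)^k\phi(a,x_3,t)$ with $a=|x'|^2$. Arbitrary values of $\phi$, $\partial_3\phi$ and $\partial_3^2\phi$ can be approximated. The forces vanish near the axis, so $4(k+1)\partial_a\phi=\partial_t\phi-\partial_3^2\phi$ there. By homogeneity, $\partial_t\phi$ is determined by $\phi$ and $\partial_3\phi$. Hence the triples $(\phi,\partial_3\phi,\partial_a\phi)$ span $\mathbb C^3$.
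\end{proof}

\section{A singular linear system for two species}\label{sec:static}

Let $M(x,\mu)$ be a static matrix function of degree $0$, positive definite in a constant scalar product and depending on finitely many parameters $\mu$. The \emph{static problem} is to find $P\in H^1_{\rm loc}$ of degree $0$ and $\mu$ such that
\begin{equation}\label{static}
\mathfrak b_\mu(P,\psi):=\int_{1<|x|<2}\nabla\psi:M^{-1}\nabla P\,dx=0
\quad\text{for all $\psi\in H^1_{\rm loc}(\R^3\setminus\{0\})$ of degree $-1$.}
\end{equation}
Its flux $W=-M^{-1}\nabla P$ is divergence free on $\R^3$, since by homogeneity no net flux crosses a sphere.

A solution is \emph{regular} if the derivative of \eqref{static} in $(P,\mu)$ is onto. By G\aa rding's inequality, the derivative in $P$ is Fredholm of index zero. At a regular solution we can thus discard parameters and prescribe $\ell(P)$, for an $L^2$-continuous linear map $\ell$ with values in $\R^{\dim\mu}$, so that the derivative becomes invertible. We then call the solution \emph{nondegenerate}.

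For static fields of degree $-1$ put
\[
c(F)=\int_{1<|x|<2}F\cdot\nabla|x|^{-1}\,dx .
\]
This functional is $G$-invariant and vanishes on divergence-free fields. Fix a smooth function $\eta_*\not\equiv0$ of $x_3/|x|$ that vanishes for $x_3\le0$.

\begin{proposition}\label{supply}
There are smooth positive static functions $a_1(\mu),a_2(\mu)$ of degree $0$, affine in $\mu$ near $0$, such that the static problem for
\begin{equation}\label{two}
M=\begin{pmatrix}1+a_1&-1\\-1&1+a_2\end{pmatrix}
\end{equation}
has a nondegenerate solution at $\mu=0$ with $c(\eta_*W_1)\ne0$.
\end{proposition}

\begin{proof}
\emph{A resistor network.} Take six vertices with potentials $p_v\in\R^2$ equal to $\pm(4,0)$, $\pm(3,3)$, $\pm(0,4)$. A \emph{link} from $u$ to $v$ is a constant matrix $M$ of the form \eqref{two}, and its current is $\mathsf i=M^{-1}(p_u-p_v)$. We use the links
\[
\begin{array}{cccc}
p_u&p_v&(1+a_1,1+a_2)&\mathsf i\\\hline
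(4,0)&(3,3)&(2,\,4/3)&(-1,-3)\\
(4,0)&(3,3)&(5/2,\,16)&(1/3,-1/6)\\
(4,0)&(0,-4)&(12,\,9/4)&(1/2,\,2)
\end{array}
\]
and their images under a change of sign and under exchange of the species.

The three listed currents leave $(4,0)$ and span $\R^2$ positively, since $9(-1,-3)+(2,-1)+7(1,4)=0$. The currents leaving $(3,3)$ have directions $(1,3)$, $(3,1)$, $(-2,1)$, $(1,-2)$, and also span $\R^2$ positively. So at each vertex there are positive weights for which the outgoing currents sum to zero. Each link thereby receives one weight at $u$ and another at $v$.

Represent the vertices by disjoint closed cubes $C_v$ in $\{1<|x|<2,\ x_3<0\}$. Represent a link by two arcs $e$ from $C_u$ to $2^{n_e}C_v$, with $n_e=\pm n$ and conductances $\alpha_\pm>0$. For large $n$ we can choose $\alpha_\pm$ so that $\alpha_++\alpha_-$ and $2^{-n}\alpha_++2^n\alpha_-$ are the two weights of the link. Then
\begin{equation}\label{kirchhoff}
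\sum_e\alpha_e\,\mathsf i_e\cdot(\psi_u-2^{-n_e}\psi_v)=0\qquad\text{for all }(\psi_v).
\end{equation}
Choose the arcs smooth and perpendicular to faces of the cubes at their ends, with all dyadic dilates of arcs and cubes otherwise disjoint. The form $\eta_*\,d|x|^{-1}$ is not closed. By deforming one arc we can therefore arrange that
\begin{equation}\label{nonzero}
\sum_e\alpha_e\,\mathsf i_{e,1}\int_e\eta_*\,d|x|^{-1}\ne0 .
\end{equation}
The parameters $\mu$ are independent shifts of $a_1$ and $a_2$ on each arc.

\emph{A stability argument.} We pass to smooth coefficients by three successive limits. In each there is a bounded approximate solution $\bar P$ whose residual tends to zero. By (G), it suffices to show that the derivative is uniformly onto. If it is not, there are $\psi$ of norm one such that $\mathfrak b(\cdot,\psi)\to0$ in the dual norm and $\partial_\mu\mathfrak b(\bar P,\psi)\to0$. Insert $P=\hat r\psi$, where $\hat r>0$ is smooth, of degree $1$, and constant on each cube. This shows that the zeroth-order part of the norm of $\psi$ stays away from zero. In each limit we obtain a contradiction by showing that it tends to zero.

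\emph{Thin tubes.} Let $\Omega_h$ be the union of the cubes, of tubes about the arcs with cross-sectional area $h^2\alpha_e\operatorname{length}(e)$, and of all their dyadic dilates. Put $a_k=1$ on the cubes. Restrict the integral in \eqref{static} to $\Omega_h$ and multiply it by $h^{-2}$. Use the squared norm
\[
h^{-2}\int_{\Omega_h}|\nabla\psi|^2+h^{-2}\int_{\rm tubes}|\psi|^2+\int_{\rm cubes}|\psi|^2
\]
over one period. As $h\to0$, a bounded sequence subconverges, strongly in the zeroth-order terms, to constants on the cubes and $H^1$ functions on the arcs. The end values match the constants. Indeed, by Poincar\'e's inequality on dyadic scales, the mean over the mouth of a tube differs from the mean over the cube by at most $Ch^{-1/2}\|\nabla\psi\|_2=O(h^{1/2})$.

Let $\bar P$ equal $p_v$ on the cubes and be affine along the tubes. Its residual tends to zero by \eqref{kirchhoff}. For $\psi$ as above, testing with functions of arclength shows that the limit is affine on each arc. The condition on $\partial_\mu\mathfrak b$ then gives
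\[
\mathsf i_{e,k}\,[M_e^{-1}(\psi_u-2^{-n_e}\psi_v)]_k=0\qquad(k=1,2).
\]
No $\mathsf i_{e,k}$ vanishes, so $\psi_u=2^{-n}\psi_v=2^n\psi_v$, and the limit is zero. Hence there is a regular solution on $\Omega_h$ for small $h$. Since $\eta_*$ vanishes on the cubes, $h^{-2}c(\eta_*W_1)$ tends to \eqref{nonzero}. Fix such an $h$.

\emph{Filling the complement.} Put $a_1=a_2=1/\eps$ outside $\Omega_h$, and weight the squared $H^1$ norm by $\eps$ there. A Sobolev extension of the previous solution has residual $O(\sqrt\eps)$. For $\psi$ as above, the limit on $\Omega_h$ vanishes because that solution is regular. The weak limit $\tilde\psi$ of $\sqrt\eps\,\psi$ vanishes on $\Omega_h$ and is harmonic outside. Testing with $u=|x|\tilde\psi$ gives $\int|\nabla u|^2/|x|=0$, because $|x|^{-1}$ is harmonic. So $\tilde\psi=0$. Fix a small $\eps$.

\emph{Smoothing.} Mollify the coefficients, including the parameter directions. They converge boundedly almost everywhere. So the residual tends to zero, and the weak limit of $\psi$ vanishes by regularity.

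In the last two steps the flux converges in $L^2$, so $c(\eta_*W_1)$ remains nonzero. Finally, shift $\mu$ so that the solution is at $\mu=0$.
\end{proof}

\section{Networks and the forces they exert}\label{sec:networks}

\subsection{Networks}

Let $\bY$ be the space of $F\in\bL$ of the form $F=F^0+F^1$, where $F^0\in L^2_{\rm loc}$ is static of degree $-1$ and $F^1\in L^p(I;L^2(\R^3))$. The decomposition is unique, and we use the sum of the three norms. The group $G$ acts strongly continuously on $\bY$. Functions $\eta\in\cA$ are bounded multipliers on $\bY$, because $|\eta-\eta(\cdot,0)|\le C(1+|\xi|)^{-2/3}$ and $2/3>1/2$.

Put $c(F)=c(F^0)$. If $c(F)=0$, then $\Delta P^0=\Div F^0$ has a solution of degree $0$, since the cokernel is spanned by $|x|^{-1}$. For each $t$, the equation $\Delta Q=\Div F^1$ has a solution in $\dot H^1(\R^3)$. We set
\[
\Pi F=F-\nabla P^0-\nabla Q .
\]
By Lemma~\ref{shell} with $\delta=0$, this is a bounded projection of $\ker c$ onto $\bY\cap\bE$.

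\begin{definition}
Let $\cK\subset\cA^n$ be a compact set of positive density vectors $z=(z_a)$. A \emph{network} over $\cK$ consists of finitely many nodes $k$ with masses $m_k>0$, a matrix
\begin{equation}\label{netM}
M(z,\mu)=C(z,\mu)+\operatorname{diag}_k\Bigl(\sum_{a}\sum_{g\in G_0}\beta_{kag}(\mu)\,gz_a\Bigr),
\end{equation}
and a continuous family $(P^0(z),\mu(z))$ of nondegenerate solutions of the static problem for $M|_{t=0}$, with a fixed $\ell$. The sums are finite. The entries of $C$ and $\beta$ are numbers, continuous in $z\in\cK$ and affine in $\mu$. For $\mu$ near $\mu(z)$ we require
\[
\beta_{kag}\ge0,\qquad m_kC_{kl}=m_lC_{lk}\le0\quad(k\ne l),\qquad \sum_lC_{kl}>0 .
\]
\end{definition}

For each $t<0$, the Lax--Milgram lemma gives a unique $Q\in\dot H^1(\R^3)$ such that
\begin{equation}\label{netW}
W(z)=-M^{-1}\nabla(P^0+Q)
\end{equation}
is divergence free. By Lemma~\ref{shell}, applied also to differences, $W\in\bY$ depends continuously on $M$ and on the static solution. It is $C^1$ in any parameter on which they depend smoothly. The \emph{force} of the network is
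\begin{equation}\label{force}
\mathcal E_a(z)=\sum_{k,g}m_k\beta_{kag}\,g^{-1}W_k(z).
\end{equation}

Let $\cW$ be the closure in $C(\cK;\bY)$ of the linear combinations of fluxes $W_k$ of networks, with coefficients in $C(\cK)$. Applying $g\in G_0$ to a network gives a network. So $\cW$ is invariant under $G$ and under averages over $G$.

Let $\cF$ be the closure in $C(\cK;\bY^n)$ of the set of forces. It is a linear space, because we may form disjoint unions, scale the masses, and replace $P^0$ by $-P^0$.

Let $K=(-x_2,x_1,0)$. The averages
\[
\langle F\rangle=\int_GgF\,dg,\qquad \sw F=\int_G(\det g)\,gF\,dg,
\]
where $\det g=\pm1$ is the orientation, are the meridional part and the part along $K$ of the $(0,0)$ mode of $F$. The operator $\sw$ annihilates gradients and fields orthogonal to $K$.

\begin{lemma}[Choice of the slow species]\label{choice}
There are finitely many admissible pairs, with densities $z^*=(z_a^*)$, such that the complex span $\cO$ of the Fourier components of their outputs has the following properties.
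\begin{enumerate}
\item Some real $G$-invariant functions $\iota=(\iota_1,\dots,\iota_m)$ in $\cO$ embed $\Sigma$ in $\R^m$.
\item At each point of $\Sigma$, the $1$-jets of $\tilde\eta$, for $\eta\in\cO$ of mode $(1,0)$, span $\mathbb C^3$. Some $\eta\in\cO$ of mode $(0,1)$ has no zero.
\item There are finitely many networks, defined and $C^1$ for $z$ near $z^*$ in $\cA^n$, with the following property. For each interior point of $\Sigma$, one of their fluxes $W$ and some $\eta\in\cO$ give $\sw(\eta W(z^*))=wK/\varrho^2$ with $w$ smooth and nonzero near that point.
\item One of these fluxes has an average $W^\circ=\langle W\rangle$ with $c(\eta_\circ W^\circ)\ne0$ at $z^*$, where $\eta_\circ$ is a positive combination of outputs.
\end{enumerate}
\end{lemma}

\begin{proof}
Proposition~\ref{rich} and compactness give (ii), as well as an immersion of $\Sigma$. An immersion separates nearby points, and uniform approximations of the coordinates separate the others. This gives (i).

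Extend the $a_k(\mu)$ of Proposition~\ref{supply} to smooth positive functions of degree $0$ on $\bH$, affine in $\mu$, and define $W$ by \eqref{netW}. By the elliptic Schauder estimate and interpolation, $W$ is continuous on $\bH$, equals the static flux at $t=0$, and depends continuously in $L^\infty(D)$ on the coefficients.

A radial divergence-free field of degree $-1$ is zero. So $W_1$ has a nonradial value at some point with $t=0$, and it is nonzero at some point with $t<0$. We may rotate and dilate the whole configuration. We may also replace $x$ by $x-b\sqrt{-t}$ with $b\in\R^3$. The coefficients then stay in $\cA$, and the flux is translated because $\nabla P^0(\cdot-b)-\nabla P^0\in L^2(\R^3)$. Thus we can arrange $W_1\cdot K\ne0$ at any given point off the axis, and that $W_1$ has a nonzero horizontal part at any given point of the axis.

Next take a small simplex about $\mu=0$ and a small constant $\lambda>0$. At each vertex, approximate $a_k(\mu)-\lambda$ in $\cA$ by positive combinations of outputs, and interpolate affinely. By nondegeneracy and the implicit function theorem we obtain a network. Its flux is uniformly close to $W$.

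Off the axis, Proposition~\ref{rich}(i) now gives a Fourier component $\eta$ of an output with $w\ne0$ at the given point. On the axis, take $\eta=(x_1+ix_2)\varrho^{-1}\phi$ with $\phi$ rotation invariant. Then $w$ is continuous up to the axis. Its value there is the mean over dilations of $-\frac i2\phi\varrho\,W_1\cdot(e_1+ie_2)$. This can be made nonzero, because Proposition~\ref{rich}(i) also approximates gradients. So every point of the compact set $\Sigma$ has a neighborhood on which some $w$ has no zero. Smoothness in the interior follows from elliptic regularity. This proves (iii).

For (iv), use the unrotated configuration, and let $\eta_\circ$ approximate a positive extension of $\eta_*$ plus a constant.
\end{proof}

Fix these pairs. Let $X^*\in\bX^n$ and $E^*\in\cD^n$ collect their species and forces. From now on $\cK$ is the set of densities of all $X$ with $\|X-X^*\|\le r$. It is compact in $\cA^n$, and we shall decrease $r$ finitely many times. We regard $\eta_\circ$ and each $\eta\in\cO$ as linear functions of $z$, given by the formulas that define them at $z^*$.

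\subsection{Multiplication by a density}

\begin{lemma}[Adding a node]\label{node}
Let $\eta=\sum\beta_{ag}\,gz_a$ be a finite sum with $\beta_{ag}\ge0$, such that $c(\eta W^\circ)\ne0$ on $\cK$. For $F\in\cW$ put
\[
F_\eta=F-\frac{c(\eta F)}{c(\eta W^\circ)}W^\circ .
\]
Then $\Pi(\eta F_\eta)\in\cW$ and $\bigl(\sum_g\beta_{ag}\,g^{-1}F_\eta\bigr)_a\in\cF$.
\end{lemma}

\begin{proof}
By continuity we may assume that $F$ and $W^\circ$ are combinations of the fluxes $W_k$ of one network. After adjoining its negative copy, $\sum_kW_k=0$. For small $\eps>0$ the equations
\begin{equation}\label{V}
V+\eps\Pi(\eta V)=F+\mu'W^\circ,\qquad c(\eta V)=0
\end{equation}
have a unique solution $(V,\mu')$. To see this, extend $\Pi$ boundedly to $\bY$, solve for $V$ by a Neumann series, and determine $\mu'$ from the second equation. As $\eps\to0$, $V\to F_\eta$ uniformly on $\cK$.

Write $F+\mu'W^\circ=\sum_k\gamma_kW_k$, with $\gamma_k$ affine in $\mu'$. By adding a constant we make all $\gamma_k$ positive. Add a node $*$ of mass one, with the new parameter $\mu'$ and the entries
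\[
M_{**}=1+\eps\eta,\qquad M_{*k}=-\theta\gamma_k,\qquad M_{k*}=-\theta\gamma_k/m_k .
\]
The sign conditions hold for small $\theta>0$. In the unknowns $P_*/\theta$ and $W_*/\theta$, the new node enters the old equations only through terms of order $\theta^2$.

At $\theta=0$ the system is therefore triangular. Its last equation, $\nabla P+(1+\eps\eta)V=\sum_k\gamma_kW_k$, is \eqref{V}. Prescribe the mean of the new static potential to be zero. The static solution is then nondegenerate, because the static part of \eqref{V} is uniquely solvable. The implicit function theorem gives a network for small $\theta$, uniformly on $\cK$.

The old fluxes and parameters change by $O(\theta^2)$, and $W_*=\theta V+O(\theta^3)$. The force changes by $\theta\eps\sum_g\beta_{ag}g^{-1}V+O(\theta^2)$. Letting $\theta\to0$, we find $V\in\cW$ and $(\sum_g\beta_{ag}g^{-1}V)_a\in\cF$. By \eqref{V}, $\Pi(\eta V)\in\cW$ as well. Now let $\eps\to0$.
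\end{proof}

\begin{corollary}\label{rules}
Let $F\in\cW$ and $\eta\in\cO$, where $\cW$ is complexified if necessary.
\begin{enumerate}
\item $\sw(\eta F)\in\cW$.
\item If $x\cdot F^0=0$ on $\cK$, then $\Pi(\eta F)\in\cW$.
\item If $F^0=0$ on $\cK$, then the vector with $F$ in place $a$ and zeros elsewhere lies in $\cF$.
\end{enumerate}
\end{corollary}

\begin{proof}
Apply Lemma~\ref{node} to $L\eta_\circ+gz_a$ and to $L\eta_\circ$, with $L$ large, and subtract. In (ii) and (iii) the correction by $W^\circ$ is zero. In (i) it is annihilated by $\sw$, because $W^\circ\cdot K=0$. Finally, each $\eta\in\cO$ is a uniform limit on $\cK$ of combinations of the $gz_a$.
\end{proof}

\subsection{Producing a prescribed force}

\begin{proposition}\label{represent}
For every $E\in\cD$ there is a $C^1$ map $\Phi_E$ from a neighborhood of $z^*$ in $\cA^n$ to $\bY\cap\bE$, with zero static part, such that $\Phi_E(z^*)=E$ and $\Phi_E|_\cK\in\cW$ for small $r$.
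\end{proposition}

\begin{proof}
In this proof all test functions and fields are complex, smooth, $G$-finite, of the appropriate degree, and supported over the interior of $\Sigma$. Let $\cV$ be the space of such fields $F$ for which $\Pi F$ has a representation of the stated kind. We show that $\cV$ contains all of them.

The space $\cV$ contains gradients of test functions. By Corollary~\ref{rules}(ii),
\begin{equation}\label{mult}
F\in\cV,\quad\Div F=0,\quad\eta\in\cO\qquad\Longrightarrow\qquad\eta F\in\cV .
\end{equation}
We use partitions of unity on $\Sigma$ without further mention.

\emph{Fields along $K$.} Let $S(z)=\sw(\eta W)$ be as in Lemma~\ref{choice}(iii). Rotation-invariant multiples of $K$ are divergence free and orthogonal to $x$, so $\Pi$ fixes them. By Corollary~\ref{rules}, $\phi(\iota(z))S(z)\in\cW$ for every polynomial $\phi$. By approximation the same holds for every smooth $\phi$ on $\R^m$. If $\phi$ vanishes near the image of $\{t=0\}$ under $\iota(z^*)$, the static part is zero for $z$ near $z^*$.

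Since $\iota(z^*)$ is an embedding and $w\ne0$, we obtain all test fields along $K$ of mode $(0,0)$. Now multiply repeatedly by the function of mode $(0,1)$ and its conjugate. By \eqref{mult}, all rotation-invariant test fields along $K$ lie in $\cV$.

\emph{Angular frequency zero.} Let $\chi$ have angular frequency $1$. Locally, $(\Delta\chi)K$ is a rotation-invariant multiple of $K$ times a nonvanishing $\eta\in\cO$ of mode $(1,0)$. So it lies in $\cV$. Hence the divergence-free field
\[
V_\chi=-i(\Delta\chi)K-\nabla\chi
\]
lies in $\cV$, and so does $\bar\eta V_\chi$ for every $\eta\in\cO$ of mode $(1,0)$. Modulo gradients and the fields already obtained, $\bar\eta V_\chi$ equals $\chi\nabla\bar\eta$. The vectors $\nabla\bar\eta$ span $\mathbb C^3$ by Lemma~\ref{choice}(ii). Thus $\cV$ contains all test fields of angular frequency $0$.

\emph{Induction.} Suppose that $\cV$ contains all test fields of angular frequency $k$. Let $\psi$ be a field of frequency $k-1$, and let $\eta,\eta'\in\cO$ have mode $(1,0)$. By \eqref{mult},
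\[
\eta\curl(\eta'\psi)-\eta'\curl(\eta\psi)=(\eta\nabla\eta'-\eta'\nabla\eta)\times\psi\in\cV .
\]
The vectors $\eta\nabla\eta'-\eta'\nabla\eta$ span the complexified meridional plane. So these cross products generate all test fields of frequency $k+1$. Negative frequencies follow by conjugation.
\end{proof}

\section{From networks to fast species}\label{sec:fast}

\begin{proposition}\label{fast}
Fix a network over $\cK$, and let $\delta$ be a sufficiently small power of $2$. For $z\in\cK$ and $\|F\|_{\bL}\le\delta^{3/4}$ there is a solution $(P,W,\mu)$ of
\begin{equation}\label{fasteq}
\delta^2\partial_tP+\Div W=0,\qquad\nabla P+M(z,\mu)W=F,
\end{equation}
with $P$ of degree $0$ and $\|P\|_\infty\le\delta^{-1/8}$. Uniformly in $z$ and $F$,
\[
|\mu-\mu(z)|+\|W-W(z)\|_{\bL}\to0\qquad(\delta\to0).
\]
For fixed $\delta$, if $z$ converges in $\cK$ and $F$ converges weakly, then $\mu$ converges, $P$ converges uniformly, and $W$ converges weakly, to the solution for the limiting data.
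\end{proposition}

\begin{proof}
Write $\hat u(x,t)=u(x,\delta^2t)$. We solve
\begin{equation}\label{hat}
\partial_t\hat P-\Div\bigl(\hat M^{-1}(\nabla\hat P-\hat F)\bigr)=0,\qquad\ell(\hat P(\cdot,0))=\ell(P^0)
\end{equation}
for $\hat P\in\mathcal H_2$ and $\mu$. By homogeneity, the $L^p_tL^2_x$ norm of $\hat W$ is equivalent to $\|W\|_{p,1/\delta}$.

\emph{Step 1: the linearization.} We claim that the derivative of \eqref{hat} at $(P^0,\mu(z))$, with $F=0$, is uniformly invertible for small $\delta$. It has index zero by Lemma~\ref{fredholm}, so it suffices to prove a uniform lower bound.

On $D$ the matrices $\hat M$ are equicontinuous in $t$ with values in $L^\infty$. Localize (M), adding a large multiple of $u$ to the operator to absorb the cutoff terms. This gives, uniformly in $\delta$,
\[
\|u\|_{\mathcal H_2}\le C\|\partial_tu-\Div(\hat M^{-1}\nabla u)\|_{L^p_tH^{-1}_x}+C\|u\|_{L^p_tL^2_x}.
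\]
As $\delta\to0$, $\hat M\to M^0:=M|_{t=0}$ boundedly almost everywhere. If the claim failed, compactness would give $z\in\cK$ and a nonzero $(u,\mu')$ with $\ell(u(\cdot,0))=0$ and
\[
\partial_tu-\Div\bigl((M^0)^{-1}\nabla u\bigr)=\Div F^0,\qquad F^0=\partial_\mu(M^0)^{-1}[\mu']\,\nabla P^0 .
\]
The coefficients and $F^0$ are static, and $M^0$ is symmetric in the scalar product given by the masses. Energy estimates for $u$ and its time derivatives therefore give
\[
\|\partial_t^2u\|_{L^2(Q_R)}\le CR^{-4}\bigl(\|u\|_{L^2(Q_{2R})}+R\|F^0\|_{L^2(Q_{2R})}\bigr)=O(R^{-3/2}).
\]
Hence $u=u_0(x)+tu_1(x)$. The function $u_1$ has degree $-2$ and lies in $L^2_{\rm loc}(\R^3)$, so it vanishes. Thus $u$ is static, which contradicts nondegeneracy.

The inverse function theorem now applies on a ball of fixed radius about $(P^0,\mu(z))$. The same argument works with the time exponent $2p$.

\emph{Step 2: the case $F=0$.} Let $Q$ be as in \eqref{netW}. Choose a smooth $Q_\eps$ of degree $0$, compactly supported in $\xi$, with $\|\nabla(Q-Q_\eps)\|_{L^{2p}(I;L^2)}\le\eps$. Finitely many such functions serve all $z\in\cK$. We have $\hat Q_\eps\to0$ in $\mathcal H_2$. The residual of $(P^0+\hat Q_\eps,\mu(z))$ in \eqref{hat} is
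\[
\partial_t\hat Q_\eps-\Div\bigl(\hat M^{-1}\nabla(\hat Q_\eps-\hat Q)\bigr).
\]
The first term is bounded and supported in $|x|\le C_\eps\delta$. So the residual has norm at most $C_\eps\delta^{3/2}+C\eps\delta^{1/2}$. Since $\eps$ is arbitrary, we obtain a solution $(P^\delta,W^\delta,\mu^\delta)$ with
\[
|\mu^\delta-\mu(z)|+\|W^\delta-W(z)\|_{2p,1/\delta}=o(\delta^{1/2}).
\]
For $1\le R\le1/\delta$ we have $\|\cdot\|_{q,R}\le\delta^{-1/2}\|\cdot\|_{q,1/\delta}$. Hence $W^\delta\to W(z)$ in measure on $D$, and Lemma~\ref{shell} bounds $W^\delta$ in $L^{2p}(D)$. Therefore $W^\delta\to W(z)$ in $\bL$.

\emph{Step 3: general $F$.} By \eqref{loss} and Step 1,
\[
|\mu-\mu^\delta|+\|W-W^\delta\|_{p,1/\delta}\le C\delta^{3/4-2/p}.
\]
Apply Lemma~\ref{shell} to the difference, whose source is $F-(M(z,\mu)-M(z,\mu^\delta))W^\delta$. This gives $\|W-W^\delta\|_{\bL}\le C\delta^{1/4-2/p}$.

In particular $W$ and $\nabla P$ are bounded in $\bL$. After rescaling time by $\delta^2$, the parabolic Morrey inequality bounds the oscillation of $P(\cdot,t)$ on each shell $\varrho\asymp R$ by $C\delta^{-2/p}$. For $-4\le t\le0$, the mean over $|x|\asymp1/\delta$ is bounded because $\hat P$ is bounded in $\mathcal H_2$. Passing through $O(|\log\delta|)$ shells gives $\|P\|_\infty\le C\delta^{-2/p}|\log\delta|\le\delta^{-1/8}$.

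The last assertion follows from these bounds, the compact embedding of $\bX$, and uniqueness in the closed ball of Step 1.
\end{proof}

\section{The self-similar solution}\label{sec:profile}

\begin{theorem}\label{profile}
For some $N$ and some constants $f_{ij}=f_{ji}>0$, system \eqref{MS} has a solution $Y$ of degree $0$ that is smooth on $\bH$, takes values in the open simplex, and is nonconstant at $t=0$.
\end{theorem}

\begin{proof}
\emph{Step 1: the slow species.} Let $\cP$ denote the equations \eqref{pair} of all chosen pairs, and apply Proposition~\ref{represent} componentwise. For $E^1,\dots,E^b\in\cD^n$ and $e\in\R^b$ put
\[
\Phi(z,e)=\Phi_{E^*}(z)+\sum_ie_i\Phi_{E^i}(z),\qquad\Psi(X,e)=\cP(X,\Phi(z,e)).
\]
Then $\Psi(X^*,0)=0$. The derivative $D_X\Psi(X^*,0)$ differs from $D_X\cP$ by a compact operator with range in $D_E\cP(\bE^n)$. So it is Fredholm, and by regularity its range and $D_E\cP(\bE^n)$ together span $\bL^n$. Since $\cD$ is dense in $\bE$, we can choose the $E^i$ so that the $D_E\cP(E^i)$ form a basis of a complement of that range.

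Restrict $X-X^*$ to a closed complement of the kernel, and fix $r<1$ small. By the inverse function theorem there is $s>0$ such that $\Psi(X,e)=S$ has exactly one solution with $\|X-X^*\|+|e|\le r$ whenever $\|S\|_{\bL}\le s$. This solution depends weakly continuously on $S$, by uniqueness and compactness of $X\mapsto z$.

\emph{Step 2: the network.} By Corollary~\ref{rules}(iii), $\Phi_{E^*}$ and the $\Phi_{E^i}$ lie in $\cF$. Take a network whose force approximates $\Phi_{E^*}$. For each $i$, add a network for $\Phi_{E^i}$ and its negative copy, with the masses multiplied by $1+e_i/2$ and $1-e_i/2$. The fluxes of the union do not depend on $e$. If the approximations are good enough, its force satisfies
\begin{equation}\label{close}
\bigl\|\bigl(z_a(\mathcal E_a-\Phi_a(z,e))\bigr)_a\bigr\|_{\bL}\le s/4\qquad(z\in\cK,\ |e|\le1).
\end{equation}
Let $\Gamma\subset G_0$ be a finite group containing every $g$ that occurs in \eqref{netM}.

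\emph{Step 3: the mixture.} Let $\|S\|_{\bL}\le s$ and $\|F\|_{\bL}\le\delta^{3/4}$. Step 1 gives $(X,e)$, and Proposition~\ref{fast} gives $(P,W,\mu)$. To each node attach the species
\[
X_k=(1+\delta P_k,\ W_k/\delta)\in\bX .
\]
The dilute species are the $gX_a$, with mass $\delta$, and the $gX_k$, with mass $m_k$, where $g\in\Gamma$. Let $a'$ be the partner of $a$, and put
\begin{align*}
Z_a&=\lambda_a\mathbf e+\lambda_aX_{a'}+\delta\sum_{k,g}m_k\beta_{kag}\,g^{-1}X_k,\\
Z_k&=\delta^2\Bigl(\bigl(\textstyle\sum_lC_{kl}\bigr)\mathbf e+\sum_{l\ne k}|C_{kl}|X_l+\sum_{a,g}\beta_{kag}\,gX_a\Bigr).
\end{align*}
For the other copies use $gZ_a$ and $gZ_k$. List all dilute species as $X_i=(u_i,j_i)$, with masses $m_i$. Then
\[
Z_i=\kappa_i\mathbf e+\sum_lk_{il}X_l,\qquad\kappa_i>0,\qquad m_ik_{il}=m_lk_{li}\ge0 .
\]
For small $\nu>0$ add a solvent with index $0$, and set
\[
(y_i,J_i)=\nu m_iX_i,\quad(y_0,J_0)=\mathbf e-\sum_i\nu m_iX_i,\qquad
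f_{i0}=\kappa_i,\quad f_{il}=1+\frac{k_{il}}{\nu m_l}.
\]
The frictions are positive and symmetric, and all densities are positive. The balance laws and the constraints in \eqref{MS} hold. The force law of the solvent follows from the others by summation, and these read
\begin{equation}\label{full}
\nabla u_i=X_i\wedge Z_i+\nu(1-\kappa_i)X_i\wedge\sum_lm_lX_l .
\end{equation}
By symmetry under $\Gamma$, it suffices to check \eqref{full} for the $X_a$ and the $X_k$.

\emph{Step 4: the fixed point.} For $X_a$, equation \eqref{full} says $\Psi(X,e)=S'$. For $X_k$, after division by $\delta$, it says $\nabla P+MW=F'$. Here
\begin{align*}
S'_a&=z_a\Bigl(\sum_{k,g}m_k\beta_{kag}\,g^{-1}W_k-\Phi_a(z,e)\Bigr)-\delta\sum_{k,g}m_k\beta_{kag}(1+\delta g^{-1}P_k)\,j_a+O_\delta(\nu),\\
F'_k&=\delta\sum_{l\ne k}|C_{kl}|(P_kW_l-P_lW_k)+\delta(1+\delta P_k)\sum_{a,g}\beta_{kag}\,gj_a+O_\delta(\nu),
\end{align*}
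and the terms $O_\delta(\nu)$ come from the last term of \eqref{full}.

Choose first $\delta$ and then $\nu$ small. By \eqref{close} and Proposition~\ref{fast},
\[
\|S'\|_{\bL}\le s,\qquad\|F'\|_{\bL}\le C\delta^{7/8}+O_\delta(\nu)\le\delta^{3/4}.
\]
So $(S,F)\mapsto(S',F')$ maps a product of closed balls in a separable reflexive space to itself. It is weakly continuous, since in every product a weakly convergent flux is multiplied by uniformly convergent factors. The Schauder--Tychonoff theorem gives a fixed point.

At the fixed point the $f_{il}$ are definite numbers and \eqref{full} holds. The solution $Y=(y_i)$ is H\"older continuous on $\bH$, hence smooth by (L) and Lemma~\ref{entropy}. It is nonconstant at $t=0$, because $z^*$ is and $r$ is small.
\end{proof}

\section{Blow-up on a bounded domain}\label{sec:local}

Put $\mathcal N(y)=\partial_ty-\Div(A(y)\nabla y)$, and let $\mathcal L$ be its linearization at $Y$. For $\gamma>0$ and functions that need not be self-similar, define
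\[
\|\phi\|_{\mathcal U}=\bigl\|\varrho^{-\gamma-5/p}\bigl(|\phi|+\varrho|\nabla\phi|+\varrho^2|\nabla^2\phi|+\varrho^2|\partial_t\phi|\bigr)\bigr\|_p,\qquad
\|g\|_{\mathcal U'}=\|\varrho^{2-\gamma-5/p}g\|_p .
\]
The Sobolev embedding on dyadic shells gives
\begin{equation}\label{pointwise}
|\phi|+\varrho|\nabla\phi|\le C\varrho^\gamma\|\phi\|_{\mathcal U}.
\end{equation}

\begin{lemma}\label{rightinverse}
For some $\gamma\in(0,1)$, the operator $\mathcal L:\mathcal U(\bH)\to\mathcal U'(\bH)$ has a bounded right inverse $\mathcal G$.
\end{lemma}

\begin{proof}
We use the Floquet transform in the dyadic scale. By Lemma~\ref{fredholm}, the operators $\varrho^{2-\zeta}\mathcal L\varrho^\zeta$, $\zeta\in\mathbb C$, form a holomorphic Fredholm family of index zero on functions of degree $0$.

The family is invertible when $\operatorname{Re}\zeta$ is very negative. Indeed, let $\mathcal L\phi=0$ with $\phi$ of degree $\zeta$, and put $e(t)=\int_{\R^3}\bar\phi\cdot\mathfrak h''(Y)\phi\,dx$. The energy estimate gives $e'\le Ce/|t|$ with $C$ independent of $\zeta$. Hence $e(t)\le4^Ce(4t)=4^C2^{2\operatorname{Re}\zeta+3}e(t)$, and $e=0$.

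By the analytic Fredholm theorem, the set where invertibility fails is discrete. It is also periodic under $\zeta\mapsto\zeta+2\pi i/\log2$. So it misses some strip $|\operatorname{Re}\zeta-\gamma|\le\eps$ with $\gamma\in(0,1)$.

For $g$ supported in $D$, the function $g_\zeta=\sum_{n\in\mathbb Z}2^{-n(\zeta-2)}g(2^nx,4^nt)$ has degree $\zeta-2$. Let $\phi_\zeta$ be the solution of $\mathcal L\phi_\zeta=g_\zeta$ of degree $\zeta$. Its mean $\phi$ over one vertical period solves $\mathcal L\phi=g$. By Cauchy's theorem, $\phi$ does not depend on $\operatorname{Re}\zeta$ in the strip. Its $\mathcal U$ norm on the $n$-th dyadic shell is therefore at most $C2^{-\eps|n|}\|g\|_p$. A general $g$ is treated by dyadic decomposition and scaling.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
Assume $x_0=0$. Let $\bar y$ be a positive constant composition. Let $\chi\in C_c^\infty(\Omega;[0,1])$ equal one near $0$, and put $\tilde Y=\chi Y+(1-\chi)\bar y$. Then $\mathcal N(\tilde Y)$ is bounded and vanishes near $x=0$.

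We work on $\Omega\times(-1,0)$, impose $\partial_\nu\phi=0$ in $\mathcal U$, and impose no initial condition. By \eqref{pointwise}, the map $\phi\mapsto\mathcal N(\tilde Y+\phi)$ is $C^1$ from a neighborhood of $0$ in $\mathcal U$ to $\mathcal U'$.

Its derivative $\tilde{\mathcal L}$ has closed range of finite codimension. To see this, take spatial cutoffs $\chi_0,\chi_1$ supported where $\chi=1$, with $\chi_0=1$ near $0$ and $\chi_1=1$ on $\operatorname{supp}\chi_0$. Take $\chi_2$ vanishing near $0$, with $\chi_2=1$ on $\operatorname{supp}(1-\chi_0)$. Let $\mathcal G_0$ solve the Neumann problem with zero initial data for a smooth parabolic operator that agrees with $\tilde{\mathcal L}$ on $\operatorname{supp}\chi_2$. Then
\[
\tilde{\mathcal L}\bigl(\chi_1\mathcal G(\chi_0g)+\chi_2\mathcal G_0((1-\chi_0)g)\bigr)-g
\]
consists of first-order commutators supported away from $x=0$. So it is compact in $g$.

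Functions vanishing near $t=0$ are dense in $\mathcal U'$. Hence the range has a finite-dimensional complement $Z$ whose elements vanish for $t>-T_0$, for some $T_0>0$. As $T\to0$, we have $\mathbf 1_{\{t>-2T\}}\mathcal N(\tilde Y)\to0$ in $\mathcal U'$. By (G), for small $T<T_0/2$ there are $\phi\in\mathcal U$ and $g\in Z$, tending to zero with $T$, such that
\[
\mathcal N(\tilde Y+\phi)=\mathbf 1_{\{t<-2T\}}\mathcal N(\tilde Y)+g .
\]
Thus $y=\tilde Y+\phi$ is a strong solution for $-2T<t<0$, and it is classical there. By \eqref{pointwise}, its range lies in a compact subset of the open simplex.

Take $y^0=y(\cdot,-T)$. By uniqueness, $y$ is the strong solution with this datum, up to a shift of time. Near the origin, \eqref{pointwise} gives
\[
|y-Y|+\varrho|\nabla(y-Y)|=O(\varrho^\gamma).
\]
Since $Y$ has degree $0$ and is nonconstant at $t=0$, the function $y(\cdot,0)$ has no limit at $0$, and $\|\nabla y(t)\|_\infty\asymp|t|^{-1/2}$. Finally, $y^0$ is close to $\bar y$ in $L^1$ if $\operatorname{supp}\chi$ and $T$ are small.
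\end{proof}

\section{Conclusion}

Whether large-data strong solutions of the Maxwell--Stefan system are global depends on the friction coefficients. They are global for an open set of coefficients containing all slope families, in every dimension and for data that may touch the boundary of the simplex. For some other positive constant frictions, in three dimensions, a uniformly positive classical solution loses continuity in finite time.

The construction gives no explicit value of $N$, and its frictions range over widely separated scales. It does not determine the least number of species that allows blow-up, which is at least four by \cite{B2}. It also leaves open the case of general frictions in dimensions one and two.

\end{document}
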